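\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\sC}{\mathsf C}
\newcommand{\sT}{\mathsf T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rn}[1]{[\![#1]\!]}
\DeclareMathOperator{\He}{Hess}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\title{Log-Sobolev inequality for the $P(\varphi)_2$ and vector $\varphi^4_3$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Log-Sobolev inequalities, uniform in the lattice spacing, for the $P(\varphi)_2$ model with an arbitrary polynomial and for the $\varphi^4_3$ model with any number of components. They hold for every mass in finite volume, and uniformly in the volume when the mass is large. The proof verifies the multiscale Bakry--\'Emery criterion of Bauerschmidt and Bodineau without correlation inequalities. Its main ingredient is an estimate on the Hessian of the solution to the Polchinski equation that holds at all field configurations, however large or rough.
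\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

Hypercontractivity and Log-Sobolev inequalities arose in the construction of the $P(\varphi)_2$ quantum field theories \cite{Nelson,Gross}, where they are applied to the free field. It is natural to ask whether the interacting measures satisfy such inequalities themselves, with constants that survive the continuum limit. The Bakry--\'Emery criterion does not answer this question, because the counterterms send the smallest eigenvalue of the Hessian of the action to $-\infty$.

Bauerschmidt and Bodineau \cite{BB} found a multiscale version of that criterion. It asks instead for a lower bound on the Hessian of the renormalised potential, which solves the Polchinski equation. The bound is needed at \emph{every} field configuration. They obtained it for the sine-Gordon model, whose interaction is bounded. For polynomial interactions, large fields are a serious obstacle. To our knowledge, the only polynomial case treated so far is the one-component $\varphi^4$ model \cite{BD}, where a correlation inequality \cite{DSS} reduces the problem to zero field. No such inequality is available for general polynomials or for vector fields.

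We verify the criterion for these models by a direct argument. Precise statements are in Section~\ref{sec:models}.

\begin{theorem}
All $P(\varphi)_2$ models, and the $O(N)$ $\varphi^4_3$ model for all $N$, satisfy Log-Sobolev inequalities uniformly in the lattice spacing. For large mass, the inequalities are also uniform in the volume.
\end{theorem}

\subsection{Covariance bounds and Log-Sobolev inequality}

Let $d\in\{2,3\}$ and $\Lambda=\epsilon\Z^d/L\Z^d$, where $0<\epsilon\le1\le L$ and $L/\epsilon$ is an integer. We write $\int f\,dx=\epsilon^d\sum_{x\in\Lambda}f(x)$. Inner products, $L^p$ norms, gradients and kernels of operators all refer to this measure. Let $A=-\Delta^\epsilon$ be the nearest neighbour Laplacian and $C_t=(A+t)^{-1}$. Thus $C_t^2(x)$ is the kernel of the operator $C_t^2$, whereas $C_t(x)^2$ is a pointwise square.

Given a polynomial $U:\R^N\to\R$ of superquadratic growth, $t\in\R$ and $h:\Lambda\to\R^N$, consider the probability measure on fields $\varphi:\Lambda\to\R^N$ given by
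\begin{equation}\label{e:nu}
\nu_{t,h}(d\varphi)\propto\exp\Big[-\frac12(\varphi,(A+t)\varphi)-\int U(\varphi(x))\,dx+(h,\varphi)\Big]d\varphi .
\end{equation}
Denote its mean by $m_{t,h}$ and its covariance operator by $\Sigma_{t,h}$. The Log-Sobolev constant $\gamma(\nu)$ of a measure $\nu$ is the largest $\gamma$ such that, for all smooth $F>0$,
\begin{equation}
\Ent_\nu(F)\le\frac2\gamma\,\E_\nu\|\nabla\sqrt F\|_2^2,\qquad
\|\nabla F\|_2^2=\epsilon^{-d}\sum_{x\in\Lambda}\Big|\frac{\partial F}{\partial\varphi(x)}\Big|^2 .
\end{equation}
This is the Dirichlet form of the Glauber (stochastic quantisation) dynamics, along which relative entropy then decays at rate $2\gamma$. We use the criterion of \cite{BB} in the following form, which is essentially that of \cite{BD}.

\begin{proposition}\label{prop:crit}
Let $\mu\in\R$, $\alpha>0$ and $\omega\ge0$. Assume that $\Sigma_{t,h}\le(t-\mu+\alpha)^{-1}+\omega(t)$ for all $t>\mu$ and all $h$. Then, for all $h$,
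\begin{equation}
\gamma(\nu_{\mu,h})\ge\alpha\exp\Big(-2\int_\mu^\infty\omega(t)\,dt\Big).
\end{equation}
\end{proposition}

\subsection{Continuum polynomial models}\label{sec:models}

Fix $N\ge1$ and a polynomial $P:\R^N\to\R$ of degree $2n\ge4$ such that, for some $c,C>0$,
\begin{equation}\label{e:P}
\He P(y)\ge(c|y|^{2n-2}-C)\,\id .
\end{equation}
For $N=1$ this only says that the leading coefficient is positive. The same is true when $P$ is a polynomial in $|y|^2$. In $d=3$ we assume that $P$ is homogeneous of degree $4$, and we set $\sT_{abij}=\partial_a\partial_b\partial_i\partial_jP$ and $\Theta_{ab}=\sum_{i,j,l}\sT_{aijl}\sT_{bijl}$. From now on $U$ is the polynomial $P$ with its standard counterterms:
\begin{equation}\label{e:U}
U(y)=e^{-\frac12C_1(0)\Delta_y}P(y)+\frac12\,y\cdot M_\infty y,\qquad
M_\infty=\begin{cases}0&(d=2),\\ \frac16\Theta\int C_1(x)^3\,dx&(d=3).\end{cases}
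\end{equation}
For the $O(N)$ model $P(y)=\frac\lambda4|y|^4$, one has $\frac16\Theta=2(N+2)\lambda^2\,\id$. We fix $\eta=1/(100n)$.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and let $P$ be as above.
\begin{enumerate}
\item[(i)] There are $\mu_0$ and $C$, depending only on $P$ and $d$, such that for all $\mu\ge\mu_0$ and all $\epsilon,L,h$,
\begin{equation}
\gamma(\nu_{\mu,h})\ge\mu\,(1-C\mu^{-\eta/2}).
\end{equation}
\item[(ii)] For every $\mu\in\R$ and $L\ge1$ there is $\gamma(P,d,\mu,L)>0$ such that $\gamma(\nu_{\mu,h})\ge\gamma(P,d,\mu,L)$ for all $\epsilon$ and $h$.
\end{enumerate}
\end{theorem}

The bound in (i) is asymptotic to the Log-Sobolev constant $\mu$ of the free field. In (ii) the constant must depend on $L$ in general, as there may be a phase transition. Both parts follow from the next estimate.

\begin{theorem}\label{thm:cov}
There are $t_0,c,C>0$, depending only on $P$ and $d$, such that for all $t\ge t_0$ and all $\epsilon,L,h$, as quadratic forms,
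\begin{equation}\label{e:cov}
\Sigma_{t,h}\le\big(t-t^{2/3}+c|m_{t,h}|^2\big)^{-1}+Ct^{-1-\eta/2}.
\end{equation}
Here $|m_{t,h}|^2$ acts by multiplication.
\end{theorem}

We now describe earlier work. For the one-component $\varphi^4_2$ and $\varphi^4_3$ models, Bauerschmidt and Dagallier \cite{BD} proved a uniform Log-Sobolev inequality whenever the susceptibility is bounded. They combine the criterion of \cite{BB} with the Ding--Song--Sun inequality \cite{DSS} and the skeleton inequalities of \cite{BFS}. Abdelghani, Bauerschmidt, Bodineau and Dagallier recently extended the Ding--Song--Sun inequality to scalar potentials of the GHS class and treated the sinh-Gordon model \cite{ABBD1,ABBD2}. Radu \cite{Radu} extended \cite{BB} to the whole subcritical range of the sine-Gordon model. By SPDE methods, exponential mixing is known for scalar $P(\varphi)_2$ models on a torus \cite{TW}, a Poincar\'e inequality for $\varphi^4_2$ with large mass \cite{KT}, and ergodicity for $\varphi^4_3$ in infinite volume at high temperature \cite{DHYZ}. We know of no earlier cutoff-independent Log-Sobolev inequality for a general $P(\varphi)_2$ model or for a vector $\varphi^4$ model.

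\subsection{The method and further directions}

We follow the Polchinski flow in the parametrisation given by Eldan's stochastic localisation \cite{Eldan,CE,BBD}. Along it, we compare the covariance with the Green function $R$ of a Schr\"odinger operator whose potential is the Hessian of the Wick-ordered polynomial at the current mean field. This amounts to approximating the effective action in the sense of \cite{Wetterich}. Controlling the error of an approximate solution along the flow is also the strategy of \cite{GM} for the sine-Gordon model.

The difficulty is that a large field suppresses the fluctuations near it and so spoils the cancellation of the counterterms. The size of this effect depends on the capacity of the large-field region, and not on its volume. We measure it by the probability $\xi$ that a random walk is killed by the large-field part of the potential. (Up to normalisation, $1-\xi$ is the landscape function of \cite{FM}.) The main observation is that $\xi$ controls the rate at which errors are produced, and that a small negative power of the scale times $\xi$ is a supersolution of the equation that propagates them.

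For the one-component $\varphi^4$ model, the volume-uniform result of \cite{BD} extends up to the critical point. We do not prove such an extension for general $P$ or $N$: uniformity in the volume is obtained only for large mass.

\section{Log-Sobolev inequality from the covariance estimate}

\subsection{Proof of Proposition~\ref{prop:crit}}

We recall \cite[Theorem~2.5]{BB}. Let $\sC_\tau=\int_0^\tau\dot\sC_\sigma\,d\sigma$ be a smooth increasing family of covariances with limit $\sC_\infty$. Let $e^{-V_\tau}$ be the convolution of $e^{-V_0}$ with the centred Gaussian measure of covariance $\sC_\tau$. Suppose that, at all fields,
\begin{equation}\label{e:BB}
\dot\sC_\tau\He V_\tau\,\dot\sC_\tau-\tfrac12\ddot\sC_\tau\ge\dot\lambda_\tau\dot\sC_\tau ,
\end{equation}
and set $\lambda_\tau=\int_0^\tau\dot\lambda_\sigma d\sigma$. Then the measure with density proportional to $e^{-V_0}$ with respect to the Gaussian measure of covariance $\sC_\infty$ satisfies $1/\gamma\le\|\dot\sC_0\|\int_0^\infty e^{-2\lambda_\tau}d\tau$. The theorem also has a qualitative continuity assumption, which holds by dominated convergence when $V_0$ is a polynomial bounded below.

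Take $\sC_\tau=(A+1+1/\tau)^{-1}$ and $V_0=\int U(\varphi)\,dx+\frac12(\mu-1)\|\varphi\|_2^2-(h,\varphi)$. Then
\[
\dot\sC_\tau=\tau^{-2}\sC_\tau^2,\qquad \dot\sC_0=\id,\qquad
\He V_\tau(\varphi)=\sC_\tau^{-1}-\sC_\tau^{-1}\Sigma\,\sC_\tau^{-1},
\]
where $\Sigma=\Sigma_{\mu+1/\tau,\,h+\sC_\tau^{-1}\varphi}$. The left-hand side of \eqref{e:BB} equals $\dot\sC_\tau^{1/2}(\tau^{-1}-\tau^{-2}\Sigma)\dot\sC_\tau^{1/2}$. We may therefore take $\dot\lambda_\tau=\alpha/(1+\alpha\tau)-\tau^{-2}\omega(\mu+1/\tau)$. This gives $\lambda_\tau\ge\log(1+\alpha\tau)-\int_\mu^\infty\omega$, and the claim follows. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

By \eqref{e:cov}, $\Sigma_{t,h}\le t^{-1}+Ct^{-1-\eta/2}$ for $t\ge t_0$. Part (i) is thus Proposition~\ref{prop:crit} with $\alpha=\mu$. For (ii) we take $\alpha=1$. It then suffices to bound $\Sigma_{t,h}$ for $\mu\le t<s$, uniformly in $\epsilon$ and $h$, for one large value $s=s(P,d,\mu)$. As in \cite{Radu}, the last scales are handled by a bounded perturbation argument.

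Choose $s\ge t_0$ so large that $0<s-\mu\le6s/5$, $s^{2/3}\le s/2$ and $Cs^{-\eta/2}\le1/4$. With $\varrho^2=4s/c$, \eqref{e:cov} gives
\begin{equation}\label{e:Sigmas}
\Sigma_{s,h}\le3/s,\qquad \Sigma_{s,h}^{-1}\ge2s\,1_{|m_{s,h}|\ge\varrho}.
\end{equation}
Let $F(h)$ be the logarithm of the normalising constant of $\nu_{s,h}$, and let $F^*$ be its Legendre transform. The map $h\mapsto m=\nabla F(h)$ is a diffeomorphism, and $\He F^*(m)=\Sigma_{s,h}^{-1}$. For any field $f$, the set of $r\in[0,1]$ with $|m(x)+rf(x)|<\varrho$ has length at most $2\varrho/|f(x)|$. Taylor's formula and \eqref{e:Sigmas} yield
\[
F^*(m+f)-F^*(m)-(h,f)\ge\int(s|f|^2-4s\varrho|f|)\,dx\ge\tfrac34s\|f\|_2^2-K,\qquad K=16s\varrho^2L^d .
\]
By duality, for all $h$ and $g$,
\begin{equation}\label{e:Fupper}
F(h+g)\le F(h)+(\nabla F(h),g)+\frac{\|g\|_2^2}{3s}+K .
\end{equation}

Now let $\mu\le t<s$. The Gaussian integral shows that $\nu_{t,h}=\int\nu_{s,g}\,\pi(dg)$, where $\pi\propto e^{-\mathcal V}$ and $\mathcal V(g)=\|g-h\|_2^2/(2(s-t))-F(g)$. Define
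\[
\tilde{\mathcal V}(g)=\sup_{g'}\Big[\mathcal V(g')+(\nabla\mathcal V(g'),g-g')+\frac{\|g-g'\|_2^2}{12s}\Big].
\]
By \eqref{e:Fupper} and $s-t\le6s/5$, we have $\mathcal V\le\tilde{\mathcal V}\le\mathcal V+K$. Moreover $\tilde{\mathcal V}-\|\cdot\|_2^2/(12s)$ is convex. By the Bakry--\'Emery criterion and the Holley--Stroock perturbation lemma \cite{BGL}, $\pi$ satisfies a Poincar\'e inequality with constant $6se^K$. Hence
\[
(f,\Sigma_{t,h}f)=\E_\pi(f,\Sigma_{s,g}f)+\Var_\pi(f,m_{s,g})\le\frac{3+54e^K}{s}\|f\|_2^2 . \eqno\qed
\]

\section{The covariance along the flow}

In this section we prove Theorem~\ref{thm:cov}. The notation $\lesssim$ allows constants depending only on $P$ and $d$. The notation $O_\Lambda$ also allows dependence on $\epsilon$ and $L$, but never on $h$. We always assume $t\ge t_0$, where $t_0=t_0(P,d)$ is large, and we often omit the index $t$.

\subsection{The flow and scaling conventions}

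Fix $s$ and $h$. Let $\varphi\sim\nu_{s,h}$, let $B$ be an independent standard Brownian motion in $L^2(\Lambda;\R^N)$, and put $h_t=h+(t-s)\varphi+B_{t-s}$. Given $(h_r)_{s\le r\le t}$, the law of $\varphi$ is $\nu_{t,h_t}$. Its mean $m_t$ and covariance $\Sigma_t$ satisfy
\begin{equation}\label{e:flow}
dm_t=\Sigma_t\,dW_t,\qquad \cD\Sigma_t=-\Sigma_t^2 ,
\end{equation}
where $W$ is a standard Brownian motion and $\cD$ denotes the drift of a process \cite{Eldan,CE}. Up to a change of variables this is the Polchinski SDE; see \cite{BBD}. Note that $m(x)$ and $m(y)$ have covariation rate $\Sigma^2(x,y)$. We write $\langle XYZ\rangle\,dt$ for the It\^o product $dX\,Y\,dZ$.

For a kernel $X$ with values in $N\times N$ matrices, $|X|$ is the scalar kernel of operator norms $|X(x,y)|$. Inequalities between scalar kernels are pointwise. We measure rows of kernels in the norm
\begin{equation}
\rn{f}_t=t\|f\|_1+t^{1-d/4}\|f\|_2,\qquad \rn{X}_t(x)=\rn{X(x,\cdot)}_t .
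\end{equation}
By Minkowski's inequality,
\begin{equation}\label{e:mink}
\rn{XY}\le|X|\,\rn{Y},
\end{equation}
where on the right a kernel acts on a function. Define $k,\rho,a,u$ by
\begin{equation}
k=t^{d/2-2},\qquad\rho^2=t^{1+\eta}k,\qquad t^a=\rho^{2n-2},\qquad u=t-t^a .
\end{equation}
Thus $a=(n-1)\eta$ if $d=2$, and $a=\frac12+\eta$ if $d=3$. Let $c_t=C_1-C_t=\int_1^tC_r^2\,dr$. By Lemma~\ref{lem:green} in the appendix, $\rn{C}\lesssim1$, $0\le C^2(x)\lesssim k$ and $1+c_t(0)=o(\rho^2)$.

In $d=3$ we also need the functions
\begin{equation}\label{e:HZ}
H_r(x)=C_r(x)\,C_r^2(x)\lesssim r^{-1/2}C_r(x),\qquad Z_r(x)=H_r(x)\,c_r(x)\lesssim C_r(x),
\end{equation}
and the matrix $M_t=\Theta\int_1^t\|Z_r\|_1dr$, which satisfies $0\le M_t\lesssim\log t$. Since $\partial_rC_r=-C_r^2$, we have $\int_1^\infty Z_r(x)\,dr=\frac16C_1(x)^3$, in agreement with \eqref{e:U}. In $d=2$ let $M_t=0$. In both cases set
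\begin{equation}
b_t(y)=\He\big(e^{-\frac12c_t(0)\Delta_y}P\big)(y)+M_t ,
\end{equation}
so that $b_\infty=\He U$.

\subsection{Large fields}

Fix an even integer $p\ge24/\eta$ and a small $c_0\in(0,1]$. The \emph{large-field potential} is
\begin{equation}
w_t(y)=t^{-2}+c_0|y|^{2n-2}\frac{|y|^p}{\rho^p+|y|^p}.
\end{equation}
We abbreviate $b=b_t(m_t(x))$, $w=w_t(m_t(x))$ and $\iota=1_{|m_t(x)|\ge\rho}$, and view these as multiplication operators. Then $w\ge\frac12c_0|m|^{2n-2}\iota\ge\frac12c_0t^a\iota$. By \eqref{e:P} and $1+c_t(0)=o(\rho^2)$,
\begin{equation}\label{e:b}
b\ge(w-t^a)\,\id,\qquad|\nabla^jb|\lesssim\rho^{-j}(w+t^a)\quad(j=0,1,2),
\end{equation}
where $\nabla$ is the derivative in $y$. Moreover,
\begin{equation}\label{e:w}
\partial_tw_t(y)\le0,\qquad|\nabla^jw|\lesssim(t^{\eta/8}/\rho)^jw\quad(j=1,2).
\end{equation}
Indeed, $|\nabla^jw|\lesssim|y|^{-j}(w-t^{-2})$. This proves the bound when $|y|\ge t^{-\eta/8}\rho$. For smaller $|y|$, the right-hand side is at most $\rho^{-j}t^{a-3}\le\rho^{-j}w$, by the choice of $p$. Define
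\begin{equation}
R=(A+t+b)^{-1},\qquad G=(A+u+w)^{-1},\qquad\xi=Gw=1-uG1,\qquad\bar\xi=\xi+t^{\eta-1/2}.
\end{equation}

\begin{lemma}\label{lem:xi}
We have $|R|\le G\le C_u$, $t^{-3}\lesssim\xi\le1$, and $\rn{R-C}\lesssim G(w+t^a)\lesssim\bar\xi$. Moreover,
\begin{equation}\label{e:smear}
C_u\xi\lesssim\frac{\log t}{t}\,\xi,\qquad C_u\bar\xi\lesssim\frac{\log t}{t}\,\bar\xi,\qquad C\iota\lesssim t^{-a}\xi .
\end{equation}
\end{lemma}

\begin{proof}
Expand the resolvents in the off-diagonal part of $-A$, which is nonnegative. With \eqref{e:b}, this gives $|R|\le G\le C_u$. It also shows that $\xi=1-uG1$ is increasing in $w$. Comparison with the constant potential $t^{-2}$ gives $\xi\gtrsim t^{-3}$. Comparison with $v=\frac12c_0t^a\iota$ gives $Cv\le(A+u+v)^{-1}v\le\xi$. The bound on $R-C=-RbC$ follows from \eqref{e:mink} and \eqref{e:b}.

It remains to bound $C_u\xi$. We have $\xi=C_uf$ with $f=w(1-\xi)\ge0$, and $C_{u/2}f=\xi+\frac u2C_{u/2}\xi\le2$. Splitting the next integral at $u\tau=8\log t$,
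\[
uC_u\xi=\int_0^\infty u\tau\,e^{-u\tau}e^{-\tau A}f\,d\tau\le8(\log t)\,\xi+8(\log t)\,t^{-4}C_{u/2}f\lesssim(\log t)\,\xi .\qedhere
\]
\end{proof}

\subsection{The approximate covariance}

It\^o's formula gives
\begin{equation}\label{e:S}
\cD R+R^2=RSR,\qquad S=-\cD b+\langle bRb\rangle ,
\end{equation}
and, since $\partial_tc_t(0)=C^2(0)$,
\begin{equation}\label{e:Db}
\cD b(x)=\frac12\sum_{i,j}\big(\Sigma^2-C^2\big)_{ij}(x,x)\,\partial_i\partial_jb(x)+\partial_tM_t .
\end{equation}
In $d=2$ we approximate $\Sigma$ by $R$ and set $Q=0$. In $d=3$ the term $S$ is not integrable in $t$, and we need a second-order correction $Q$, which we now define.

Let $\bar m=\vartheta(|m|/\rho)\,m$, where $\vartheta$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
q_t(x,y)=\bar m(x)\otimes\bar m(y)-c_t(x-y)\,\id,\qquad\text{so that }|q_t|\lesssim t^a .
\]
For a matrix $X$, let $\sT[X]_{ab}=\sum\sT_{abij}X_{ij}$ and $\sT'[X]_{ab}=\sum\sT_{aijl}\sT_{bij'l}X_{jj'}$. Thus $\sT'[\id]=\Theta$. For a matrix-valued function $f$ on $\Lambda^2$, define the kernel
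\begin{equation}
(\cK_rf)(x,y)=H_r(x-y)\,\sT'[f(x,y)]+\frac12\delta(x-y)\int H_r(x-z)\,\sT\big[\sT[f(z,z)]\big]dz .
\end{equation}
Finally, identifying $Z_r$ with a convolution operator, let
\begin{equation}
Q_{t,r}=\cK_rq_t+\Theta\,(Z_r-\|Z_r\|_1\id),\qquad Q=-\int_t^\infty Q_{t,r}\,dr .
\end{equation}

\begin{lemma}\label{lem:Q}
For $d=3$ and $r\ge t$,
\begin{equation}\label{e:Q}
|Q_{t,r}|\lesssim t^\eta(C_r+r^{-1}\id),\qquad\rn{Q_{t,r}C}\lesssim t^\eta r^{-1}(t/r)^{1/8}.
\end{equation}
In particular, $\rn{QC}\lesssim t^\eta$ and $\rn{RQC}\lesssim t^{\eta-1}$.
\end{lemma}

\begin{proof}
By \eqref{e:HZ}, $|\cK_rq_t|\lesssim t^ar^{-1/2}(C_r+r^{-1}\id)$. This gives the first bound, and the contribution of $\cK_rq_t$ to the second. The row of $(Z_r-\|Z_r\|_1\id)C$ at $x$ is $\int Z_r(x-y)\,(C(y,\cdot)-C(x,\cdot))\,dy$. By \eqref{e:HZ} and \eqref{e:shift}, its norm is $\lesssim t^{1/8}r^{-9/8}$.
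\end{proof}

The error of our approximation is $D=\Sigma-R+RQC$. From \eqref{e:flow}, \eqref{e:S} and $\cD C=-C^2$, we obtain
\begin{gather}
\cD D=-RD-D\Sigma-R\,\cS,\label{e:D}\\
\cS=SR-(\cD Q)C-SRQC+\langle bRQ\rangle C-QC(\Sigma-C).\label{e:cS}
\end{gather}

\begin{proposition}\label{prop:H}
For all $t\ge t_0$, the following holds for every external field and at every point of $\Lambda$:
\begin{equation}\label{e:H}
\rn{D_t}_t\le t^{-\eta/2}\xi_t+t^{-2/3}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
By \eqref{e:H} and Lemma~\ref{lem:Q}, the rows of the symmetric operator $\Sigma-R$ have $L^1$ norm $\lesssim t^{-1-\eta/2}$. Its operator norm therefore obeys the same bound. By \eqref{e:b}, $R^{-1}\ge u+w\ge t-t^{2/3}+c|m|^2$ as quadratic forms.
\end{proof}

We prove Proposition~\ref{prop:H} by a continuity argument, decreasing $t$ from $+\infty$. Note first that \eqref{e:H} at time $t$, together with Lemmas~\ref{lem:xi}--\ref{lem:Q}, implies
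\begin{equation}\label{e:cons1}
\rn{\Sigma-R}\lesssim t^{-\eta/2}\xi+t^{-2/3},\qquad\rn{\Sigma-C}\lesssim\bar\xi\lesssim1 .
\end{equation}
By the Cauchy--Schwarz inequality, it then also implies
\begin{equation}\label{e:cons2}
|\Sigma^2(x,y)|\lesssim k,\qquad|(\Sigma^2-C^2)(x,y)|\lesssim k\,(\bar\xi(x)+\bar\xi(y)).
\end{equation}
The main step is the following bound on the source term.

\begin{proposition}\label{prop:source}
If \eqref{e:H} holds at time $t$, then
\begin{equation}
\rn{\cS}\lesssim\ell,\qquad\text{where }\ \ell=t^{-\eta}\big(t^{-1}w+\xi+t^{-1}\big).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:source} for $d=2$}

Here $\cS=SR$, so $\rn{\cS}\lesssim|S|1$. By \eqref{e:b}, \eqref{e:Db}, \eqref{e:cons2} and Lemma~\ref{lem:xi},
\[
|S|1\lesssim k\,\bar\xi\,|\nabla^2b|+k\,|\nabla b|\,G|\nabla b|\lesssim k\rho^{-2}(w+t^a)\,\bar\xi=t^{-1-\eta}(w+t^a)\,\bar\xi .
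\]
Since $a+\eta<\frac12$, this is $\lesssim t^{-1-\eta}(w+t^a\xi+1)\lesssim\ell$. \qed

\subsection{Proof of Proposition~\ref{prop:source} for $d=3$}

Now $k=t^{-1/2}$, $\rho^2=t^a=t^{1/2+\eta}$, $\eta=1/200$, and $b=\frac12\sT[m\otimes m-c_t(0)\id]+M_t$. We will repeatedly use that
\begin{equation}\label{e:adm}
t^{-3/4+\eta}(\log t)^2\,\bar\xi\lesssim\ell .
\end{equation}
We first identify the leading part of $S$.

\begin{lemma}\label{lem:Sprime}
The kernel $S'=S-Q_{t,t}$ satisfies $|S'|1\lesssim\ell$.
\end{lemma}

\begin{proof}
\emph{The term $\cD b$.} Let $\bar b(x)=\frac12\sT[q_t(x,x)]$. Then $|\bar b|\lesssim t^a$ and $|b-\bar b|\lesssim w+\log t$. We have
\[
\Sigma-C+C\bar bC=(\Sigma-R)-R(b-\bar b)C-(R-C)\bar bC .
\]
By \eqref{e:cons1} and Lemma~\ref{lem:xi}, this has norm $\lesssim\xi+t^{-2/3}+t^{a-1}\bar\xi\lesssim\xi+t^{-2/3}$. Insert this into $\Sigma^2-C^2=(\Sigma-C)C+C(\Sigma-C)+(\Sigma-C)^2$, and use $\bar\xi^2\lesssim\xi+t^{-2/3}$. The result is
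\[
(\Sigma^2-C^2)(x,x)=-2\int H_t(x-z)\,\bar b(z)\,dz+O\big(k(\xi(x)+t^{-2/3})\big).
\]
By \eqref{e:Db}, up to an error $\lesssim\ell$, the multiplication operator $-\cD b$ is therefore the second term of $\cK_tq_t$ minus $\Theta\|Z_t\|_1$.

\emph{The It\^o term.} Summing over repeated indices,
\[
\langle bRb\rangle_{ab}(x,y)=\sT_{aijl}\,m_j(x)\,\Sigma^2_{ll'}(x,y)\,R_{ii'}(x,y)\,\sT_{bi'j'l'}\,m_{j'}(y).
\]
We replace, in this order, $m(x)$ by $\bar m(x)$, $m(y)$ by $\bar m(y)$, $\Sigma^2$ by $C^2$, and $R$ by $C$. Since $|m-\bar m|\lesssim|m|\iota\lesssim w/\rho$ and $G|m|\lesssim1/\rho$, the row sums of the four errors are bounded by constants times
\[
k\rho^{-2}w,\qquad k\,\xi,\qquad k\rho^2(\bar\xi\,G1+G\bar\xi),\qquad k\rho^2t^{-1}\bar\xi .
\]
Each is $\lesssim\ell$, by $k\rho^{-2}=t^{-1-\eta}$, $k\rho^2=t^\eta$, \eqref{e:smear} and \eqref{e:adm}. What remains is
\[
H_t(x-y)\,\sT'[\bar m(x)\otimes\bar m(y)]=H_t(x-y)\,\sT'[q_t(x,y)]+\Theta Z_t(x-y).
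\]
These are the other two terms of $Q_{t,t}$.
\end{proof}

Since $\cD Q=Q_{t,t}-\int_t^\infty\cK_r(\cD q)\,dr$, the identity \eqref{e:cS} becomes
\begin{equation}\label{e:six}
\cS=S'R+Q_{t,t}(R-C)-SRQC+\langle bRQ\rangle C-QC(\Sigma-C)+\int_t^\infty\cK_r(\cD q)\,C\,dr .
\end{equation}
We bound the six terms using \eqref{e:mink}.

\emph{First three terms.} The first is covered by Lemma~\ref{lem:Sprime}. By \eqref{e:Q} and \eqref{e:smear}, the second has norm $\lesssim t^\eta(C+t^{-1})\bar\xi\lesssim t^{\eta-1}(\log t)\bar\xi$. The third has norm $\lesssim t^{\eta-1}|S|1\lesssim t^{\eta-1}(t^{\eta-1}+\ell)$. Both are $\lesssim\ell$.

\emph{Fourth term.} The covariation rate of $m(x)$ with any entry of $q$ is $\lesssim k\rho$, and $\int_t^\infty\|H_r\|_1dr\lesssim t^{-1/2}$. Hence
\[
|\langle bRQ\rangle|1\lesssim|\nabla b|\,k\rho\,t^{-1/2}\,G1\lesssim t^{-2}(w+t^a)\lesssim\ell .
\]

\emph{Fifth term.} Split the integral defining $Q$ at $r=t^{5/4}$. By the second bound in \eqref{e:Q}, the part $r>t^{5/4}$ contributes $\lesssim t^{-1+\eta-1/32}\lesssim\ell$. For the other part we use the first bound in \eqref{e:Q}, $C_r\le C$, and \eqref{e:smear} twice. Its contribution is
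\[
\lesssim t^{5/4+\eta}(C+t^{-1})\,C\bar\xi\lesssim t^{-3/4+\eta}(\log t)^2\bar\xi\lesssim\ell .
\]

\emph{Sixth term.} We have $|\cD\bar m|\lesssim(\rho/t+k/\rho)\,\iota$, and $\partial\bar m/\partial m$ is bounded and equals the identity where $\iota=0$. With $\partial_tc_t=C^2$ and \eqref{e:cons2}, this gives
\[
|\cD q(x,y)|\lesssim t^{\eta-1/2}(f(x)+f(y)),\qquad f=\iota+\bar\xi\lesssim1 .
\]
Using \eqref{e:HZ}, and splitting again at $r=t^{5/4}$, the norm of the sixth term is
\[
\lesssim t^{\eta-1/2}\int_t^\infty r^{-1/2}(C_rf+r^{-1}f)\,dr\lesssim t^{\eta+1/8}\,Cf+t^{\eta-9/8}+t^{\eta-1}f .
\]
By \eqref{e:smear} and $\iota\lesssim t^{-a}w$, this is $\lesssim t^{-3/8}\xi+t^{\eta-7/8}(\log t)\bar\xi+t^{\eta-9/8}+t^{-3/2}w\lesssim\ell$. \qed

\subsection{Propagation of the error}

For $t\ge s$, define $\Phi_t,\bar\Phi_t,\Psi_t$ to be the identity at $t=s$ and to solve
\begin{equation}
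\partial_t\Phi_t=\Phi_tR_t,\qquad\partial_t\bar\Phi_t=\bar\Phi_tG_t,\qquad\partial_t\Psi_t=\Sigma_t\Psi_t .
\end{equation}
Lemma~\ref{lem:xi} implies $|\Phi_t|\le\bar\Phi_t$. Since $G1\le1/u$, we also have $\bar\Phi_t1\lesssim t/s$.

\begin{lemma}\label{lem:prop}
Assume that \eqref{e:H} holds at all times $t>s$. Then
\begin{equation}\label{e:super}
\E\int_s^\infty t^{-1-\eta/2}\,\bar\Phi_t\xi_t\,dt\le\frac4\eta\,s^{-\eta/2}\xi_s ,
\end{equation}
and, for every kernel $X$ and every $t\ge s$, almost surely,
\begin{equation}\label{e:right}
\rn{X\Psi_t}_s\lesssim\rn{X}_t .
\end{equation}
\end{lemma}

\begin{proof}
It\^o's formula applied to $\xi=1-uG1$ gives
\begin{equation}\label{e:Dxi}
\cD\xi=-(\partial_tu)\,G\xi+G\big[(\cD w)(1-\xi)\big]-G\langle wGw\rangle(1-\xi).
\end{equation}
By \eqref{e:w} and \eqref{e:cons2}, both $\cD w$ and $|\langle wGw\rangle|1$ are bounded above by a constant times $t^{-1-3\eta/4}w$. Also $1-\partial_tu=at^{a-1}$. With \eqref{e:smear}, we get $\cD\xi+G\xi\le O(t^{-1-3\eta/4})\,\xi$. For $t_0$ large, it follows that
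\[
\cD\big(t^{-\eta/2}\bar\Phi_t\xi_t\big)\le-\frac\eta4\,t^{-1-\eta/2}\bar\Phi_t\xi_t .
\]
The process on the left is nonnegative, so this proves \eqref{e:super}.

For \eqref{e:right}, note that $|\Sigma_r|\le C_r+J_r$ with $J=(C_u-C)+|\Sigma-R|$. By \eqref{e:cons1} and $C_u-C=t^aC_uC$, we have $\rn{J_r}_r\lesssim r^{-\eta/2}$. The row of $|X\Psi_t|$ at $x$ is bounded by $y_s$, where the row vector $y_r\ge0$ solves
\[
-\partial_ry_r=y_r(C_r+J_r),\qquad y_t=|X|(x,\cdot).
\]
Gr\"onwall's inequality gives $r\|y_r\|_1\lesssim t\|y_t\|_1$. Hence $\rn{y_rJ_r}_r\lesssim r^{-1-\eta/2}\rn{y_t}_t$. When $J=0$, the propagator from $r$ to $s$ is $(A+r)C_s=\id+(r-s)C_s$. It satisfies
\[
\rn{y\,(\id+(r-s)C_s)}_s\le\rn{y}_s+r\|y\|_1\rn{C_s}_s\lesssim\rn{y}_r .
\]
Duhamel's formula thus yields $\rn{y_s}_s\lesssim\rn{y_t}_t+\int_s^t\rn{y_rJ_r}_r\,dr\lesssim\rn{y_t}_t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:H}}

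The continuity argument needs some qualitative information on a fixed lattice.

\begin{lemma}\label{lem:fixed}
(i) There is $t_\Lambda<\infty$ such that, for $t\ge t_\Lambda$, \eqref{e:H} holds and
\begin{equation}\label{e:terminal}
\|D_t\|=O_\Lambda(t^{-5/2})(1+\|m_t\|_\infty)^{2n-2}.
\end{equation}
(ii) For $t$ in a compact subset of $[t_0,\infty)$, the quantities $\Sigma$, $D$, $\cD D$ and $\cD\xi$ are bounded uniformly in the external field.
\end{lemma}

\begin{proof}
(i) For large $t$, the exponent in \eqref{e:nu} has Hessian at most $-t/2$. Hence $\psi=\varphi-m$ has moments $\E|\psi(x)|^j=O_\Lambda(t^{-j/2})$. Integration by parts gives
\[
\Sigma-R=-R\Cov(\mathcal N,\varphi),\qquad\mathcal N(x)=\nabla U(\varphi(x))-\nabla U(m(x))-b(x)\psi(x).
\]
Since $C_1(0)-c_t(0)$ and $M_\infty-M_t$ are $O_\Lambda(1/t)$, Taylor's formula shows that
\[
|\Cov(\mathcal N(x),\varphi(y))|=O_\Lambda(t^{-3/2})(1+|m(x)|)^{2n-2}.
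\]
Moreover $H_r$ and $Z_r$ are $O_\Lambda(r^{-3})$, so $\|Q\|=O_\Lambda(t^{a-2})$. This proves \eqref{e:terminal}. As $G(1+|m|)^{2n-2}\lesssim\bar\xi$, it also gives $\rn{D}=O_\Lambda(t^{-1/2})\bar\xi$, which implies \eqref{e:H} for large $t$.

(ii) By \eqref{e:P}, $U$ is the sum of a convex function and a bounded one. The Holley--Stroock lemma therefore gives $\|\Sigma\|=O_\Lambda(1)$. The kernel $q$ and its derivatives are bounded. In \eqref{e:D}, \eqref{e:cS} and \eqref{e:Dxi}, every unbounded factor is thus $O_\Lambda(1+w)$ and has a factor $R$ or $G$ immediately to its left. Since $Gw\le1$, all terms are bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:H}]
Let $s$ be the infimum of all $s'\ge t_0$ such that \eqref{e:H} holds for all $t\ge s'$. It is finite by Lemma~\ref{lem:fixed}(i). Start the flow at time $s$ from an arbitrary external field. By \eqref{e:D}, the drift of $\Phi_tD_t\Psi_t$ is $-\Phi_tR_t\cS_t\Psi_t$. By Lemma~\ref{lem:fixed}(ii), all these processes are bounded on bounded time intervals. Therefore
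\[
D_s=\E\,\Phi_TD_T\Psi_T+\E\int_s^T\Phi_tR_t\,\cS_t\Psi_t\,dt .
\]
The first term tends to $0$ as $T\to\infty$. Indeed, $\Phi_T$ and $\Psi_T$ are $O_\Lambda(T)$, the bound \eqref{e:terminal} holds, and the moments of $m_T$ are bounded by those of $\nu_{s,h}$ by Jensen's inequality.

By \eqref{e:smear}, $G\ell\lesssim t^{-1-\eta}(\xi\log t+t^{-1})$. Combining \eqref{e:mink}, \eqref{e:right}, Proposition~\ref{prop:source} and \eqref{e:super}, we find
\[
\rn{D_s}_s\lesssim\E\int_s^\infty\bar\Phi_tG_t\ell_t\,dt\lesssim\Big(\sup_{t\ge s}t^{-\eta/2}\log t\Big)s^{-\eta/2}\xi_s+s^{-1-\eta}.
\]
The implicit constant depends only on $P$ and $d$. If $t_0=t_0(P,d)$ is large enough, then for every external field
\begin{equation}\label{e:half}
\rn{D_s}_s\le\tfrac12\big(s^{-\eta/2}\xi_s+s^{-2/3}\big).
\end{equation}

Suppose that $s>t_0$, and start the flow at a time $s'\in[t_0,s)$. By Lemma~\ref{lem:fixed}(ii),
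\[
D_{s'}=\E D_s+O_\Lambda(s-s'),\qquad\E\xi_s=\xi_{s'}+O_\Lambda(s-s'),
\]
uniformly in the external field. Together with \eqref{e:half}, this implies \eqref{e:H} at all times $s'$ close enough to $s$, which contradicts the definition of $s$. Hence $s=t_0$.
\end{proof}

\appendix
\section{Green function estimates}

\begin{lemma}\label{lem:green}
Let $t\ge1$. The kernel $C_t$ is nonnegative and decreasing in $t$, and
\begin{equation}
\|C_t\|_1=1/t,\qquad0\le C_t^2(x)\le\|C_t\|_2^2\lesssim t^{d/2-2}.
\end{equation}
Moreover $0\le c_t(x)\le c_t(0)$, with $c_t(0)\lesssim\log t$ if $d=2$ and $c_t(0)\lesssim t^{1/2}$ if $d=3$. If $d=3$ and $|y|$ denotes the distance to $0$ on the torus, then
\begin{equation}\label{e:shift}
\int C_t(y)|y|^{1/4}dy\lesssim t^{-9/8},\qquad\rn{C_t(\cdot+y)-C_t}_t\lesssim(t^{1/2}|y|)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Write $C_t=\int_0^\infty e^{-t\tau}p_\tau\,d\tau$, where $p_\tau$ is the transition density of the random walk generated by $-A$. This gives positivity, monotonicity and the $L^1$ norm. The eigenvalues of $A$ are comparable to $|\kappa|^2$, for $\kappa\in(2\pi/L)\Z^d$ in the Brillouin zone. Since $L,t\ge1$,
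\[
\|C_t\|_2^2\lesssim L^{-d}\sum_\kappa(|\kappa|^2+t)^{-2}\lesssim t^{d/2-2}.
\]
The bounds on $c_t=\int_1^tC_r^2\,dr$ follow.

The first bound in \eqref{e:shift} follows from $\int p_\tau(y)|y|^2dy\le2d\tau$ and Jensen's inequality. For the $L^2$ part of the second, Parseval's identity gives
\[
\|C_t(\cdot+y)-C_t\|_2^2\lesssim L^{-3}\sum_\kappa\frac{(|\kappa||y|)^{1/2}}{(|\kappa|^2+t)^2}\lesssim|y|^{1/2}t^{-1/4}.
\]
For the $L^1$ part, the one-dimensional walk on $\epsilon\Z$ has a unimodal law whose largest atom is $\lesssim\epsilon\tau^{-1/2}$. Hence $\|p_\tau(\cdot+y)-p_\tau\|_1\lesssim|y|\tau^{-1/2}$, and this bound passes to the torus. Integrating in $\tau$ gives $t\|C_t(\cdot+y)-C_t\|_1\lesssim\min(1,t^{1/2}|y|)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABBD1} O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. The Ding--Song--Sun inequality for a class of even ferromagnets. arXiv:2609.08980.
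\bibitem{ABBD2} O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. Log-Sobolev inequality for the sinh-Gordon model. arXiv:2609.28091.
\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BB} R.~Bauerschmidt and T.~Bodineau. Log-Sobolev inequality for the continuum sine-Gordon model. \emph{Comm. Pure Appl. Math.} 74, 2021. arXiv:1907.12308.
\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. \emph{Probab. Surv.} 21, 2024.
\bibitem{BD} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich and A.~Sokal. A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. \emph{Comm. Math. Phys.} 91, 1983.
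\bibitem{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. arXiv:2203.04163.
\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem{DHYZ} P.~Duch, M.~Hairer, J.~Yi and W.~Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. Preprint, 2025.
\bibitem{Eldan} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem{FM} M.~Filoche and S.~Mayboroda. Universal mechanism for Anderson and weak localization. \emph{Proc. Natl. Acad. Sci. USA} 109, 2012.
\bibitem{Gross} L.~Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97, 1975.
\bibitem{GM} M.~Gubinelli and S.-J.~Meyer. The FBSDE approach to sine-Gordon up to $6\pi$. Preprint, 2024.
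\bibitem{KT} F.~Kunick and P.~Tsatsoulis. Gradient-type estimates for the dynamic $\varphi^4_2$-model. Preprint, 2022.
\bibitem{Nelson} E.~Nelson. A quartic interaction in two dimensions. In \emph{Mathematical Theory of Elementary Particles}. MIT Press, 1966.
\bibitem{Radu} A.~F.~Radu. Log-Sobolev inequality for the sine-Gordon model in the subcritical regime. arXiv:2611.01403.
\bibitem{TW} P.~Tsatsoulis and H.~Weber. Spectral gap for the stochastic quantization equation on the 2-dimensional torus. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54, 2018.
\bibitem{Wetterich} C.~Wetterich. Exact evolution equation for the effective potential. \emph{Phys. Lett. B} 301, 1993.
\end{thebibliography}

\end{document}
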